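# Maximal Growth of Freak Waves on Unstable Condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the amplitude of a solution of the focusing nonlinear Schrödinger equation (NLSE) with smooth bounded initial data grows at most linearly in time. For localized perturbations of a condensate of amplitude $A$, the largest possible growth rate is exactly $8A^3/(3\pi)$. This rate is attained asymptotically by explicit multisoliton solutions, and along a sequence of times by a generic Schwartz perturbation, however small.

*– Introduction –* A theory of freak waves should say how high a wave can rise in a given time. We answer this question for the focusing NLSE, the basic model of modulational instability on deep water and in optical fibers.

Many exact solutions on a condensate of amplitude $A$ are known. Zakharov and Gelash [1] obtained by dressing the soliton with one pole in general position, also found in [2]. It contains the Kuznetsov, Akhmediev and Peregrine solutions. They later treated any number of poles and found solitons that are small perturbations of the condensate at one moment [3]. Solutions with several poles on the cut go back to [4]. When solitons are focused at one point, their amplitudes add [5]. In particular, rational solutions reach arbitrarily large heights [6]. Each of these solutions is nevertheless bounded for all time. So are the finite-gap solutions, whose maxima were found in [7]. The long-time asymptotics for rapidly decaying perturbations without discrete spectrum [8] is bounded as well.

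Much less is known for general data. Kotani, Wang, Xu and Zhang [9] recently proved global existence for smooth bounded data. Their bounds come from compactness and, as they point out, give no explicit growth law. Athanassoulis [10] proved global existence for bounded data with square integrable derivative, with an amplitude bound exponential in time.

Here we find the exact law for smooth data. The growth is at most linear, and every localized perturbation of the condensate, of any size, satisfies

$$\limsup_{t\to\infty}\frac1t\sup_x|\varphi(x,t)|\le\frac{8A^3}{3\pi}.\tag{1}$$

For small nondecaying perturbations the same holds with a slightly larger constant (Theorem 1). We then superpose solitons of [1] so as to attain this rate from an almost unperturbed condensate (Theorem 2). Finally we show that equality in (1) is generic among Schwartz perturbations (Theorem 3).

We use two matrix solutions of the Zakharov–Shabat system, one entire in the spectral parameter and one analytic away from the spectrum. This pairing underlies the robust inverse scattering transform [11]. Weyl solutions on contours approaching the real axis are used in [9]. The new step is to glue the logarithms of the norms of the two matrices into one subharmonic function.

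*– NLSE via Weyl solutions –* We write the NLSE as

$$i\varphi_t+\tfrac12\varphi_{xx}+(|\varphi|^2-A^2)\varphi=0,\tag{2}$$

the complex conjugate of the form used in [1]. Changing $A$ in (2) only multiplies $\varphi$ by a phase factor. The scaling $\varphi\mapsto A^{-1}\varphi(x/A,t/A^2)$ lets us put $A=1$.

Initial data $\varphi_0$ belong to $C_b^\infty$, the space of bounded functions with all derivatives bounded. We put $\|f\|_{C^k}=\max_{j\le k}\|f^{(j)}\|_\infty$. By [9, Theorem 3], such data have a unique global solution in $C^\infty(\mathbb R;C_b^\infty)$, which depends continuously on $\varphi_0\in C_b^\infty$. We use nothing else from [9].

Equation (2) is equivalent to the compatibility of $\psi_x=U\psi$ and $\psi_t=V\psi$, where

$$U=\begin{pmatrix}-i\lambda&\varphi\\-\bar\varphi&i\lambda\end{pmatrix},\qquad V=\lambda U+\frac i2\begin{pmatrix}|\varphi|^2-1&\varphi_x\\ \bar\varphi_x&1-|\varphi|^2\end{pmatrix}.\tag{3}$$

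Write $\lambda=\xi+i\eta$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$, and let $t\ge0$. Define $S(x,t,\lambda)$ by $S_t=VS$, $S|_{t=0}=1$. It is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$. The Hermitian part of $V$ has operator norm at most $|\eta|(2|\xi|+|\varphi|)$. Hence, for $\eta\ge0$,

$$0\le\log\|S\|=\log\|S^{-1}\|\le t\eta\Big(2|\xi|+\sup_{\mathbb R\times[0,t]}|\varphi|\Big).\tag{4}$$

Fix $0<\delta<1$ and $B>0$. We assume

$$\|\varphi_0\|_{C^7}\le B,\qquad|\varphi_0(x)|\le1,\qquad|\varphi_0'(x)|\le\varepsilon,\tag{5}$$

where $\varepsilon=\varepsilon(\delta,B)\le1$ is chosen below. The last two inequalities hold either for all $x$ (case I) or outside a bounded interval (case II). In this section and the next, constants may depend on $\delta$ and $B$, and in case II on $\varphi_0$. They do not depend on $x$ or $t$ unless we say so.

Put

$$d_1=\max(|\xi|,\eta-1),\qquad d_2=\eta\langle\xi\rangle^3,\qquad\Omega_\delta=\{d_1>\delta,\ d_2>\delta\}.$$

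The domain $\Omega=\Omega_\delta$ is the upper half-plane with thin neighborhoods of the cut $(0,i]$ and of the real axis removed. Fix also a smooth function $0\le\vartheta\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

We first solve $\psi_x=U\psi$ for a potential $p\in C_b^\infty$ and $\lambda\in\Omega_{\delta/2}$. The vector $E_+(m,1)^T$, with $E_+=\exp\int_0^x(i\lambda-\bar pm)$, is a solution if

$$m'=-2i\lambda m+p+\bar pm^2.\tag{6}$$

Let $\tilde m$ be a bounded approximate solution, with residual $r=-2i\lambda\tilde m+p+\bar p\tilde m^2-\tilde m'$. Put $\omega=-2i\lambda+2\bar p\tilde m$, and suppose that for some $\gamma>0$

$$\operatorname{Re}\int_x^y\omega\ge\gamma(y-x)-1\quad(y\ge x),\qquad100\|p\|_\infty\|r\|_\infty\le\gamma^2.\tag{7}$$

We find $z=m-\tilde m$ from

$$z(x)=-\int_x^\infty e^{-\int_x^y\omega}\,(r+\bar pz^2)(y)\,dy.$$

By (7), the right side is a contraction of the ball $\|z\|_\infty\le6\|r\|_\infty/\gamma$. Since $i\lambda-\bar pm=-\omega/2-\bar pz$, we obtain

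$$|m-\tilde m|\le\frac{6\|r\|_\infty}{\gamma},\qquad\Big|\frac{E_+(y)}{E_+(x)}\Big|\le2e^{-\gamma(y-x)/4}\quad(y\ge x).\tag{8}$$

Wronskians are constant, so a solution decaying at $+\infty$ is unique up to a factor. Thus $m$ does not depend on the choice of $\tilde m$. For the two choices below the iterates are analytic in $\lambda$, and therefore so is $m$.

For large $|\lambda|$ take $\tilde m=\sum_{j=1}^km_j\lambda^{-j}$ with $k\ge7$, where

$$2im_1=p,\qquad2im_{j+1}=-m_j'+\bar p\sum_{l=1}^{j-1}m_lm_{j-l}.$$

Then $r=O(|\lambda|^{-k})$. A direct computation gives

$$\operatorname{Re}\omega=\big(\log(1+|\tilde m|^2)\big)'+\frac{2\eta(1-|\tilde m|^2)+2\operatorname{Re}(r\overline{\tilde m})}{1+|\tilde m|^2}.$$

Since $\eta>\delta\langle\xi\rangle^{-3}/2$, conditions (7) hold with $\gamma=\eta$ for $|\lambda|\ge R_k$. There

$$|m-\tilde m|\le C_k|\lambda|^{3-k},\qquad m=\frac p{2i\lambda}+\frac{p'}{4\lambda^2}+O(|\lambda|^{-3}).\tag{9}$$

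Here $R_k$ and $C_k$ depend only on $k$, $\delta$ and a bound for $\|p\|_{C^k}$. No smallness is needed.

For $|\lambda|<R_7+1$ we assume $|p|\le1$ and $|p'|\le2\varepsilon$, and take

$$\tilde m=\frac p{i(\lambda+\rho)},\qquad\rho=\sqrt{\lambda^2+|p|^2},\quad\operatorname{Im}\rho>0.$$

These $\lambda$ lie in a compact set disjoint from the cut and the real axis, so $\operatorname{Im}\rho$ is bounded away from zero. Also $\omega=-2i\rho$ and $r=-\tilde m'=O(\varepsilon)$. Thus (7) holds with a fixed $\gamma$ if $\varepsilon$ is small.

The same construction for $\bar p(-x)$, followed by reflection, gives a solution $E_-(1,n)^T$ decaying at $-\infty$. Here $E_-=\exp\int_0^x(-i\lambda+pn)$ and

$$n=\frac{\bar p}{2i\lambda}-\frac{\bar p'}{4\lambda^2}+O(|\lambda|^{-3}).$$

The function $1-mn$ equals $1+O(|\lambda|^{-2})$ in the first region and $2\rho/(\lambda+\rho)+O(\varepsilon)$ in the second. We take $R_7$ large and then $\varepsilon$ small, so that $1-mn$ is bounded away from zero.

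In case I put $p=\varphi_0$, $a(\lambda)=1$ and

$$M_0=\begin{pmatrix}1&m\\n&1\end{pmatrix}.$$

In case II put $p=(1-\vartheta(|x|/X))\varphi_0$. For large $X$ we have $|p|\le1$ and $|p'|\le2\varepsilon$, and $\|p\|_{C^7}$ is at most an absolute multiple of $B$. Let $\psi_\pm$ be the solutions for the potential $\varphi_0$ that coincide with the above decaying solutions for $p$ on $\pm x\ge2X$. Put

$$M_0=(\psi_-/E_-,\ \psi_+/E_+).$$

Then $\det M_0=a(\lambda)(1-mn)$, where $a$ is a ratio of Wronskians, analytic and independent of $x$.

We claim that in both cases, uniformly for $x\in\mathbb R$ and $\lambda$ in the closure of $\Omega$,

$$M_0=1+Y_0(x)/\lambda+O(|\lambda|^{-2}),\tag{10}$$

with $Y_0$ bounded and skew-Hermitian. Only case II needs an argument.

For $x\le-2X$ the second column of $M_0$ is $a(m,1)^T+b(\lambda)(E_-/E_+)(1,n)^T$ with $b$ analytic, and $|E_-/E_+|\le4$ by (8). The first column for $x\ge2X$ is similar. So $M_0$ is uniformly bounded for bounded $\lambda$.

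For large $\lambda$ the columns are $\alpha(1,n^0)^T$ and $\beta(m^0,1)^T$, where $m^0,n^0$ are the functions constructed above for the potential $\varphi_0$. We have $\beta'/\beta=\bar pm-\bar\varphi_0m^0$, and $\beta=1$ for $x\ge2X$. By (9), $\beta=1+ic(x)/\lambda+O(|\lambda|^{-2})$ for $x\ge-2X$, with $c$ real and bounded. Likewise $\alpha$ has this form for $x\le2X$. The identity

$$\alpha\beta(1-m^0n^0)=a(1-mn)$$

at $x=0$ shows that $a$ has this form. It then gives the same for $\alpha$ and $\beta$ at every $x$. This proves (10).

Now let $\sigma_3=\operatorname{diag}(1,-1)$ and define

$$M=S\,M_0\,e^{i(\lambda^2+1/2)t\sigma_3}.\tag{11}$$

By compatibility, $S$ maps solutions of the $x$-equation at time $0$ to solutions at time $t$. By (4) it preserves their decay. In some half-plane $\eta\ge R'$, formula (9) applies to $\varphi(\cdot,\tau)$ for all $0\le\tau\le t$. There the second column of $SM_0$ is $\kappa\,(m,1)^T$, with $m$ taken at the current time, and

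$$\frac{\kappa_t}\kappa=V_{21}m+V_{22}=i\big(\lambda^2+\tfrac12\big)+\frac{\varphi\bar\varphi_x-\bar\varphi\varphi_x}{4\lambda}+O(|\lambda|^{-2}).$$

For the first column, $V_{11}+V_{12}n$ has the same expansion with the opposite sign. The coefficient of $1/\lambda$ is imaginary. Therefore

$$M=1+Y/\lambda+O(|\lambda|^{-2})\quad(\eta\ge R'),\qquad Y^\dagger=-Y,\qquad Y_{12}=\frac{\varphi(x,t)}{2i}.\tag{12}$$

The number $R'$ and the remainder in (12) may depend on the solution and on $t$. They will not enter the final estimate.

Since $\det M=\det M_0$, we have $\operatorname{tr}Y=\operatorname{tr}Y_0$. The largest eigenvalue of the Hermitian matrix $-iY$ is thus at least $(|\varphi|-|\operatorname{tr}Y_0|)/2$. Hence

$$|\varphi(x,t)|\le2\lim_{\eta\to\infty}\eta\log\|M(x,t,i\eta)\|+C.\tag{13}$$

*– Bound on the amplitude –* Fix $x$ and $t$. The functions $u=\log\|S\|$ and $v=\log\|M\|$ are continuous and subharmonic in $\lambda$. For $2\le s\le3$ let

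$$\Pi=\{\eta>0:\ \min(d_1/\sqrt\delta,\ d_2/\delta)<s\},$$

and let $\partial\Pi$ denote its boundary in the open upper half-plane. The domains $\Omega$ and $\Pi$ cover this half-plane, with $\partial\Omega\subset\Pi$ and $\partial\Pi\subset\Omega$. The function $a$ has finitely many zeros in $\Omega$. We choose $s$ so that none lies on $\partial\Pi$.

Because $Y_0$ is skew-Hermitian, (10) gives $\log\|M_0^{\pm1}\|\le C(1+\eta)|\lambda|^{-2}$ for large $\lambda$. Also $\eta\langle\xi\rangle\ge\delta\langle\xi\rangle^{-2}$ on both contours. So there is a constant $L>0$ such that $L\eta\langle\xi\rangle$ bounds $\log\|M_0\|$ on $\partial\Omega$ and $\log\|M_0^{-1}\|$ on $\partial\Pi$. By (11),

$$v\le u+g\ \text{ on }\partial\Omega,\qquad u\le v+g\ \text{ on }\partial\Pi,\qquad g=2t|\xi|\eta+L\eta\langle\xi\rangle.\tag{14}$$

We need a function that passes from at most $-g$ to $g$ between the contours. Put

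$$\vartheta_1=\vartheta\Big(\frac{|\xi|}{\sqrt\delta}\Big)\vartheta\Big(\frac{\eta-1}{\sqrt\delta}\Big),\qquad\vartheta_2=\vartheta\Big(\frac{d_2}\delta\Big),$$

$$f_1=4\delta\eta\vartheta_1+4\eta\langle\xi\rangle\vartheta_2,\qquad f_2=\eta\langle\xi\rangle(1-2\vartheta_1-2\vartheta_2),$$

$$f=2t|\xi|\eta-tf_1+Lf_2.$$

On $\partial\Pi$ both cutoffs vanish, so $f=g$. At points of the half-plane outside $\Omega$, either $\vartheta_2=1$, or $\vartheta_1=1$ and $|\xi|\le\delta$. So there $f_1\ge4|\xi|\eta$ and $f\le-g$.

The Laplacian of $2t|\xi|\eta$ is the measure $4t\eta\,d\eta$ on the imaginary axis. Add to it $(t|\Delta f_1|+L|\Delta f_2|)\,d\xi\,d\eta$, and let $\mu$ be the restriction of the sum to $\Pi$. Then $\mu\ge\Delta f$ in $\Pi$.

With absolute constants, $\Delta(\delta\eta\vartheta_1)$ is $O(1)$ and is supported on a set of area $O(\sqrt\delta)$. Likewise $\Delta(\eta\langle\xi\rangle\vartheta_2)$ is $O(\langle\xi\rangle^4/\delta)$ and is supported in $\eta\le2\delta\langle\xi\rangle^{-3}$. Hence $\int_\Pi\eta|\Delta f_1|=O(\sqrt\delta)$. The same estimates, together with $\Delta(\eta\langle\xi\rangle)=\eta\langle\xi\rangle^{-3}$, give $\int_\Pi\eta|\Delta f_2|\le C$. The imaginary axis contributes $4t\int_0^{1+s\sqrt\delta}\eta^2d\eta$. Thus

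$$\int\eta\,d\mu\le\Big(\frac43+C_0\sqrt\delta\Big)t+C,\tag{15}$$

with $C_0$ absolute.

Introduce the Green potential

$$G(\lambda)=\frac1{2\pi}\int\log\Big|\frac{\lambda-\bar\zeta}{\lambda-\zeta}\Big|\,d\mu(\zeta).$$

It is continuous and nonnegative for $\eta>0$, and $\Delta G=-\mu$. The area density of $\mu$ is at most $C(1+t)\eta^{-4/3}$, and $\eta<4$ on $\Pi$. The integral of the logarithm along a horizontal line is at most $2\pi\operatorname{Im}\zeta$. The part of $\mu$ on the axis has potential at most $Ct$. This gives the first of the bounds

$$G\le C(1+t),\qquad\limsup_{y\to\infty}yG(iy)\le\frac1\pi\int\eta\,d\mu.\tag{16}$$

The second holds because for $\lambda=iy$, $y>4$, the logarithm is at most $2y\operatorname{Im}\zeta/(y-4)^2$.

Now define

$$h=\begin{cases}u-f-G&\text{in }\Pi\setminus\Omega,\\ \max(u-f,\,v)-G&\text{in }\Pi\cap\Omega,\\ v-G&\text{in }\Omega\setminus\Pi.\end{cases}$$

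The function $u-f-G$ is subharmonic in $\Pi$, and $v-G$ is subharmonic in $\Omega$. By (14), $v\le u-f$ on $\partial\Omega$ and $u-f\le v$ on $\partial\Pi$. The gluing theorem [12, Theorem 2.4.5] shows that $h$ is subharmonic in the whole upper half-plane.

By (4), $\limsup h\le0$ at every real point. By (4) and (10)–(12), $h\le C'(1+|\lambda|)$ and $h$ is bounded above on the imaginary axis, with constants that may depend on the solution and on $t$. The Phragmén–Lindelöf principle in the two quadrants shows that $h$ is bounded above. The maximum principle in the half-plane then gives $h\le0$. In particular, for $\eta>0$,

$$\log\|M\|\le G\ \text{ in }\Omega,\qquad\log\|S\|\le G\ \text{ outside }\Omega.\tag{17}$$

From (13) and (15)–(17),

$$|\varphi(x,t)|\le\frac2\pi\Big(\frac43+C_0\sqrt\delta\Big)t+C.$$

Negative times follow from the symmetry $\varphi\mapsto\bar\varphi(x,-t)$. Renaming $\delta$, we have proved the following.

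**Theorem 1.** *For all $\delta,B>0$ there is $\varepsilon>0$ with this property. If $\varphi_0\in C_b^\infty$ has $\|\varphi_0\|_{C^7}\le B$, and $|\varphi_0|\le1$, $|\varphi_0'|\le\varepsilon$ outside a bounded interval, then*

$$|\varphi(x,t)|\le\Big(\frac8{3\pi}+\delta\Big)|t|+C\qquad\text{for all }x,t.$$

*If the two inequalities hold on the whole line, $C$ depends only on $\delta$ and $B$.*

Scaling gives two consequences. First, suppose that $\varphi_0'\to0$ and $\limsup|\varphi_0|\le A$ as $|x|\to\infty$. Rescaling by an arbitrary $A'>A$ and letting $\delta\to0$, we obtain (1). This covers condensates with different phases at the two ends, such as those produced by the soliton of [1].

Second, let $\varphi_0\in C_b^\infty$ be arbitrary and put $K=\max_{j\le7}\|\varphi_0^{(j)}\|_\infty^{1/(j+1)}$. Rescaling by a large absolute multiple of $K$ leads to case I. Hence, with an absolute constant,

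$$|\varphi(x,t)|\le C(K+K^3|t|).\tag{18}$$

*– Extremal solitonic solution –* We use the standard dressing formula [3, 13]. Let $\psi_j$, $j\in J$, be finitely many nonzero vector solutions of the linear system for $\varphi=1$, at distinct points $\lambda=i\eta_j$ with $\eta_j>0$. Then

$$\varphi=1+2\sum_{j,k}\psi_{j,1}(\Gamma^{-1})_{jk}\bar\psi_{k,2},\qquad\Gamma_{kj}=\frac{\psi_k^\dagger\psi_j}{\eta_j+\eta_k},\tag{19}$$

solves (2). Multiplying $\psi_j$ by nonzero scalar functions does not change (19).

We place all poles on the cut: $\eta_j=\cos\alpha_j$ with $0<\alpha_j<\pi/2$. Let $\mathbf e(\alpha)=(e^{i\alpha/2},-e^{-i\alpha/2})^T$. The vectors $\mathbf e(\pm\alpha_j)$ are eigenvectors of $U$ with eigenvalues $\pm i\sin\alpha_j$, and $V=\lambda U$. Up to a scalar factor we may therefore take

$$\psi_j=\mathbf e(\alpha_j)-z_j\mathbf e(-\alpha_j),\qquad z_j=\exp(t\sin2\alpha_j-2ix\sin\alpha_j).$$

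The matrix $\Gamma$ is the Gram matrix of the functions $\psi_je^{-\eta_jy}$ on $y>0$. It is thus positive definite for all values of the $z_j$. So the solution is smooth and quasiperiodic in $x$, and it belongs to our class.

At $x=t=0$ every $\psi_j$ is proportional to $(1,1)^T$. The entries of the inverse of the Cauchy matrix $[1/(\eta_j+\eta_k)]$ sum to $2\sum\eta_j$. This gives the known addition rule [5]

$$\varphi(0,0)=1+2\sum_j\eta_j.\tag{20}$$

It remains to find how far back in time one must go for the solution to be uniformly close to the condensate.

Formula (19) equals $\det[\Gamma_{kj}+2\bar\psi_{k,2}\psi_{j,1}]/\det\Gamma$. The terms $\mathbf e(a)$ of $\psi_j$ and $\mathbf e(b)$ of $\psi_k$ contribute $1/\cos\frac{a+b}2$ to the entry in the denominator. They contribute $-e^{i(a+b)}/\cos\frac{a+b}2$ to the entry in the numerator.

For $I\subset J$ put $a^I_j=-\alpha_j$ if $j\in I$ and $a_j^I=\alpha_j$ otherwise, and let $\theta_I=\sum_ja_j^I$. Expansion in rows and columns gives

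$$\varphi=(-1)^{|J|}\frac{\sum_{I,I'}w_{II'}e^{i(\theta_I+\theta_{I'})}}{\sum_{I,I'}w_{II'}},\qquad w_{II'}=D(a^I,a^{I'})\prod_{j\in I}(-z_j)\prod_{k\in I'}(-\bar z_k),\tag{21}$$

where $D(a,b)=\det[1/\cos\frac{a_j+b_k}2]$. Expansions of this type are known [4, 14]. We need an estimate that is uniform in the number of solitons.

The kernel $1/\cos\frac{a+b}2$ is positive definite on $(-\pi/2,\pi/2)$, since it equals $\sec\frac a2\sec\frac b2\sum_{l\ge0}(\tan\frac a2\tan\frac b2)^l$. The Cauchy–Schwarz inequality for Gram determinants gives $D(a,b)^2\le D(a,a)D(b,b)$. By Cauchy's determinant formula,

$$D(a,a)=\prod_j\frac1{\cos a_j}\prod_{j<k}\frac{\sin^2\frac{a_j-a_k}2}{\cos^2\frac{a_j+a_k}2}.$$

Consequently

$$\sqrt{\frac{D(a^I,a^I)}{D(a^\emptyset,a^\emptyset)}}=\prod_{j\in I,\,k\notin I}\Big|\frac{\sin(\alpha_j+\alpha_k)}{\sin(\alpha_j-\alpha_k)}\Big|\le\prod_{j\in I}P_j,\qquad P_j=\prod_{k\ne j}\Big|\frac{\sin(\alpha_j+\alpha_k)}{\sin(\alpha_j-\alpha_k)}\Big|,$$

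because every factor is at least one. Summing over $I$ and $I'$, we find

$$\sum_{(I,I')\ne(\emptyset,\emptyset)}\frac{|w_{II'}|}{w_{\emptyset\emptyset}}\le\prod_j(1+P_j|z_j|)^2-1.\tag{22}$$

We now choose the poles

$$\eta_j=\sqrt{j/N},\qquad j\in J\subset\{1,\dots,N-1\}.\tag{23}$$

For $0<\beta<\pi/2$ consider

$$\log\Big|\frac{\sin(\alpha+\beta)}{\sin(\alpha-\beta)}\Big|=\log\Big|\frac{\tan\alpha+\tan\beta}{\tan\alpha-\tan\beta}\Big|=2\sum_{l\ge1}\frac{\sin2l\alpha\,\sin2l\beta}l.$$

This function is nonnegative and increases as $\beta$ approaches $\alpha$ from either side. The poles (23) have spacing $1/N$ in the variable $\cos^2\beta$. So the sum defining $\log P_j$ is bounded by the corresponding integral:

$$\log P_j\le N\int_0^{\pi/2}\log\Big|\frac{\sin(\alpha_j+\beta)}{\sin(\alpha_j-\beta)}\Big|\sin2\beta\,d\beta=\frac{\pi N}2\sin2\alpha_j.$$

The right side is the instability growth rate $\sin2\alpha_j$ multiplied by a time $\pi N/2$ that is the same for every soliton. This is the reason for the choice (23). At $t=-T$ we get

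$$\sum_jP_j|z_j|\le\Theta,\qquad\Theta=\sum_{j\in J}e^{-(T-\pi N/2)\sin2\alpha_j}.$$

Continue $z_j$ and $\bar z_j$ analytically from real $x$ to the strip $|\operatorname{Im}x|\le1$. Their moduli grow by a factor of at most $e^2$. Shift time by $T$ and multiply the solution by a constant phase. By (20)–(22), if $\Theta$ is below a small absolute constant, we obtain a solution with

$$\sup_{|\operatorname{Im}x|\le1}|\varphi(x,0)-1|\le C\Theta,\qquad|\varphi(0,T)|=1+2\sum_{j\in J}\sqrt{j/N},\tag{24}$$

where $C$ is absolute.

Take $J=\{1,\dots,N-1\}$. The height in (24) is then at least $4N/3-1$. Also

$$\sin2\alpha_j=\frac{2\sqrt{j(N-j)}}N\ge\sqrt{\frac{2\min(j,N-j)}N}.$$

So $\Theta\le Ce^{-\tau}$ whenever $T\ge\pi N/2+\tau\sqrt N$ with $\tau\ge1$.

Given $T$ and $\varepsilon$, let $\tau$ be a large absolute multiple of $\log(1/\varepsilon)$ and put $N=\lfloor\frac2\pi(T-\tau\sqrt T)\rfloor$. If $N<2$, take the condensate itself. This proves the following.

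**Theorem 2.** *There is an absolute constant $C$ such that, for all $T>0$ and $0<\varepsilon\le1/2$, some multisoliton solution on the condensate satisfies*

$$\sup_{|\operatorname{Im}x|\le1}|\varphi(x,0)-1|\le\varepsilon,\qquad|\varphi(0,T)|\ge\frac{8T}{3\pi}-C\sqrt T\log\frac1\varepsilon-3.$$

Let $H_\varepsilon(t)$ be the supremum of $|\varphi(x,t)|$ over all $x$ and all data with $\|\varphi_0-1\|_{C^7}\le\varepsilon$. Theorem 1, rescaled by $1+\varepsilon$, and Theorem 2, with Cauchy's estimates, give

$$\frac8{3\pi}\le\liminf_{t\to\infty}\frac{H_\varepsilon(t)}t\le\limsup_{t\to\infty}\frac{H_\varepsilon(t)}t\le\frac8{3\pi}+o(1)\qquad(\varepsilon\to0).$$

The lower bound holds for every $\varepsilon>0$.

The poles (23) have density proportional to $\eta$. The same density occurs on zero background for the semicircular pulse that undergoes Talanov self-focusing [15]. We do not use this connection in the proofs.

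*– Localized perturbations –* The perturbations in Theorem 2 do not decay in $x$. To cut them off we need a bound on the influence of distant data. A local stability estimate on fixed time intervals is given in [9]. We need arbitrary powers of the distance, with controlled dependence on time.

Let $\varphi_0,\hat\varphi_0\in C_b^\infty$ have $C^7$ norms at most $B$ and coincide on $[x-\ell,x+\ell]$, where $\ell\ge1$. We claim that for every $k\ge7$ and $t\ge0$,

$$|\varphi(x,t)-\hat\varphi(x,t)|\le C_ke^{Ct}\ell^{1-k/4}.\tag{25}$$

Here $C_k$ depends on $k$ and a bound for the $C^k$ norms of the data, while $C$ depends only on $B$.

After a rescaling determined by $B$, both data are in case I with $\delta=1/2$. On $[x,x+\ell]$, equation (6) shows that $(m-\hat m)E_+\hat E_+$ is constant. By (8), $|m-\hat m|\le Ce^{-c\eta\ell}$ at the point $x$, for $\lambda\in\partial\Omega$. The two polynomials $\tilde m$ agree at $x$, so (9) also gives $|m-\hat m|\le C_k|\lambda|^{3-k}$. The same bounds hold for $n-\hat n$.

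On $\partial\Omega$ we have $\eta\ge c|\lambda|^{-3}$. Using the first bound for $|\lambda|\le\ell^{1/4}$ and the second for $|\lambda|>\ell^{1/4}$, we get

$$\int_{\partial\Omega}\|M_0-\hat M_0\|\,|d\lambda|\le C_k\ell^{1-k/4}.\tag{26}$$

Put $Z=M\hat M^{-1}$ and $Z_0=S\hat S^{-1}$. The entire function $Z_0$ lies in $SU(2)$ for real $\lambda$. Hence $Z_0(\lambda)=\sigma_2\overline{Z_0(\bar\lambda)}\sigma_2$, where $\sigma_2$ is the Pauli matrix. Extend $Z$ to the mirror image of $\Omega$ by the same rule. Let $\Sigma$ be the oriented boundary of $\Omega$ together with that of its mirror image.

By (16) and (17), $Z$ is bounded in these two domains and $Z_0$ is bounded between them. Apply Cauchy's formula in the three regions with the kernel $(\zeta-\lambda)^{-1}-(\zeta-\lambda')^{-1}$, add the results, and let $\lambda'\to i\infty$. This gives

$$Z(\lambda)=1+\frac1{2\pi i}\int_\Sigma\frac{Z(\zeta)-Z_0(\zeta)}{\zeta-\lambda}\,d\zeta.$$

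The integral converges by (26), because on $\partial\Omega$

$$\|Z-Z_0\|=\|S(M_0-\hat M_0)\hat M_0^{-1}\hat S^{-1}\|\le e^{C(1+t)}\|M_0-\hat M_0\|.$$

Letting $\lambda\to i\infty$ and using (12), we find $\|Y-\hat Y\|\le\frac1{2\pi}\int_\Sigma\|Z-Z_0\|\,|d\zeta|$. This proves (25).

Let $\mathcal S$ be the Schwartz space. For $\sigma>0$ let $\mathcal U_\sigma$ be the set of $\varphi_0\in1+\mathcal S$ such that $|\varphi(x,t)|>(\frac8{3\pi}-\sigma)t$ for some $x$ and some $t>1/\sigma$. It is open by continuous dependence. To prove that it is dense, it suffices to approximate $1+w$, for any $w\in C_c^\infty$, in any one of the norms $\max_{j\le l}\|\langle x\rangle^l\partial_x^j(\cdot)\|_\infty$, $l\ge1$.

Fix a small $\nu>0$ and let $\hat\varphi$ be the solution (24) with

$$J=\{j:\nu N\le j\le(1-\nu)N\},\qquad T=(1+\nu)\pi N/2.$$

Now $\sin2\alpha_j\ge2\nu$, so

$$\Theta\le Ne^{-\pi\nu^2N},\qquad|\hat\varphi(0,T)|\ge\Big(\frac43-4\nu\Big)N-1.$$

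Put $\ell=e^{\nu^2N/l}$ and

$$\varphi_0(x)=1+w(x)+\vartheta\Big(\frac{|x-3\ell|}\ell\Big)\big(\hat\varphi(x-3\ell,0)-1\big).$$

By (24) and Cauchy's estimates, the last term has norm $O(\ell^l\Theta)$, which tends to zero as $N\to\infty$. Each $C^k$ norm of $\varphi_0$ and of $\hat\varphi(\cdot,0)$ is bounded uniformly in $N$.

For large $N$ we have $\varphi_0(x)=\hat\varphi(x-3\ell,0)$ on $[2\ell,4\ell]$. By (25),

$$|\varphi(3\ell,T)-\hat\varphi(0,T)|\le C_k\exp\Big(CT-\Big(\frac k4-1\Big)\frac{\nu^2N}l\Big).$$

Since $C$ does not depend on $k$, we can fix $k$ so that the right side tends to zero as $N\to\infty$. Thus $\varphi_0\in\mathcal U_\sigma$ if $\nu$ is small and $N$ is large.

Baire's theorem applied to $\bigcap_j\mathcal U_{1/j}$, together with (1) and scaling, gives our last result.

**Theorem 3.** *Let $A>0$. For all $\varphi_0$ in a dense $G_\delta$ subset of $A+\mathcal S$,*

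$$\limsup_{t\to\infty}\frac1t\sup_x|\varphi(x,t)|=\frac{8A^3}{3\pi}.$$

*– Conclusion –* To leading order, a weakly perturbed condensate needs the time $3\pi H/(8A^3)$ to produce a wave of very large height $H$. Solitons with poles at $iA\sqrt{j/N}$ achieve this time, and no other small smooth perturbation is asymptotically faster. Arbitrarily small Schwartz perturbations can generate unbounded waves at this maximal rate, so the bounded asymptotics of [8] does not extend to generic Schwartz data.

Our upper bounds use seven derivatives of the data and do not cover the rough solutions of [10]. The genericity in Theorem 3 is topological, and the high waves constructed in its proof appear far from the origin. Their probability in a random wave field is not determined here.
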